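# Nori's question for all regular rings containing a field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a regular ring containing a field, $I\subset A[T]$ an ideal, and $P$ a projective $A$-module of rank $n\ge\dim(A[T]/I)+2$. We prove that every surjection $P[T]\to I/I^2T$ lifts to a surjection $P[T]\to I$. This answers Nori's question, in the form posed by Das and Keshari, completely in equal characteristic. We show that the bound is optimal for every $n\ge2$. The same construction disproves Murthy's complete intersection conjecture over every field.

## 1. Introduction

Das and Keshari [DK, Question 1.1] pose the following form of a question of Nori [Ma, Appendix].

> Let $A$ be a regular ring, $I\subset A[T]$ an ideal, and $P$ a projective $A$-module of rank $n\ge\dim(A[T]/I)+2$. Does every surjection $P[T]\to I/I^2T$ lift to a surjection $P[T]\to I$?

### Previous results

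Mandal [Ma] gave a positive answer when $I$ contains a monic polynomial. After work of Mandal–Varma [MV] and Bhatwadekar–Sridharan [BS], Bhatwadekar and Keshari [BK] treated regular domains essentially of finite type over an infinite perfect field, for $\operatorname{ht}I=n$ and $2n\ge\dim A+3$. Das [D1] removed perfectness.

The main theorem of [DK] gives a positive answer when $A$ is a regular domain **essentially of finite type over an infinite field** and
$$n+\operatorname{ht}I\ge\dim A[T]+2. \tag{1}$$
To my knowledge this is still the best general result for regular rings.

Banerjee and Das [BD] showed that in the theorem of [BK], smoothness is needed only at the maximal ideals containing $I\cap A$. In directions not pursued here, they improved some bounds over $\overline{\mathbb F}_p$, and Jebasingh [J] studied non-normal affine domains with smooth normalisation.

### New results

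Write $T=(T_1,\dots,T_r)$, $R=A[T]$ and $\mathfrak t=(T_1,\dots,T_r)R$.

**Theorem A.** *Let $A$ be a Noetherian ring, $I\subset R$ an ideal, and $P$ a finitely generated projective $A$-module of rank*
$$n\ge\dim(R/I)+2.$$
*Assume that $A_{\mathfrak m}$ is regular and contains a field for every maximal ideal $\mathfrak m\supset I\cap A$. Then every surjection $P[T]\to I/I^2\mathfrak t$ lifts to a surjection $P[T]\to I$.*

In particular, **the question has a positive answer for every regular ring containing a field**. This improves the main theorem of [DK] in four ways.

1. The ring need not be essentially of finite type over the field, and the field may be finite.
2. Condition (1) is replaced by the exact hypothesis of the question. This is strictly weaker, even for local rings of smooth complex varieties. For example, if $A=\mathbb C[x_1,\dots,x_{2n-2}]_{(x)}$ and $I=(x_1T-1,x_2,\dots,x_n)$, then $\dim A[T]/I=n-2$, but (1) fails.
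3. Any number of variables is allowed.
4. As in [BD], regularity is required only along $V(I\cap A)$.

The question in mixed characteristic is not settled here.

For $n=2$ the bound was known to be optimal [BS, Example 3.15]. It is optimal in every rank.

**Theorem B.** *For every $n\ge2$ there are a polynomial ring $A$ over $\mathbb R$, an ideal $I\subset A[T]$ (one variable $T$) with $A[T]/I$ smooth of dimension $n-1$, and a surjection $A[T]^n\to I/I^2T$ that does not lift to a surjection onto $I$.*

Let $\mu$ denote the minimal number of generators. Murthy's conjecture, which arose from a question in [Mu], asserts that $\mu(I)=\mu(I/I^2)$ for every ideal $I$ of a polynomial ring over a field. Mohan Kumar [MK] proved it when $\mu(I/I^2)\ge\dim V(I)+2$, and Das [D2] improved this bound over $\overline{\mathbb F}_p$. A claimed proof for a large class of fields was withdrawn; see the erratum to [F].

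**Theorem C.** *Let $k$ be any field and $n\ge3$. The ideal*
$$I=(x_1,\dots,x_n)\cap\Big(1-\sum_{i=1}^n x_iy_i,\ w_1,\dots,w_{n-1}\Big)\subset k[x,y,w]$$
*has $I/I^2$ free of rank $n$, but $\mu(I)=n+1$. There is also a smooth irreducible closed subvariety of codimension $n$ in $\mathbb A^{4n-1}_k$ that has trivial normal bundle and is not a complete intersection.*

### Method

We organise the surjective lifts into a Zariski sheaf of spaces, over any Noetherian ring (§3). Off $V(I)$, its homotopy sheaves are described by Morel's theory (§4). Along $V(I)$ we replace its stalks by points. The obstructions to a global section then come from the cohomology of $V(I)$ in degrees at least $n-1$, so they vanish (§5). No earlier case of Nori's question is used.

The idea of deriving descent from Quillen patching comes from Schlichting [Sc] and Asok–Hoyois–Wendt [AHW], who used it for bundles. The analytic model is the Oka principle of Forster and Ramspott [FR]. Section 6, which proves Theorems B and C, is independent of §§3–5.

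## 2. Tools

For a commutative ring $B$, put
$$B[\Delta^q]=B[t_0,\dots,t_q]/(\textstyle\sum t_i-1)=B[t_1,\dots,t_q].$$
For a functor $\Phi$, let $\operatorname{Sing}\Phi(B)$ be the simplicial set $q\mapsto\Phi(B[\Delta^q])$. Sheaves of spaces are meant in the homotopical sense of [Lu]. The topology is the Zariski topology unless stated otherwise.

Call a space *simple* if it is nonempty and connected and $\pi_1$ acts trivially on $\pi_i$ for all $i\ge1$. If a presheaf of spaces has simple stalks, its homotopy sheaves at different local base points are canonically isomorphic. They therefore glue to abelian sheaves $\pi_i$, functorially.

For an associative, possibly non-unital algebra $\Lambda$, let $(1+\Lambda)^\times$ be the group of units of the form $1+\lambda$ in its unitalisation.

**Lemma 2.1 (Quillen).** *Let $a,b\in B$ be comaximal, let $\Lambda$ be an associative, possibly non-unital $B$-algebra, and let $t=(t_1,\dots,t_q)$. Every $\theta\in(1+\Lambda_{ab}[t])^\times$ with $\theta(0)=1$ factors as $\theta_1\theta_2$, with $\theta_1\in(1+\Lambda_a[t])^\times$, $\theta_2\in(1+\Lambda_b[t])^\times$ and $\theta_i(0)=1$.*

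*Proof.* For unital algebras and one variable, this is [Q, Lemma 1 and the proof of Theorem 1]. For non-unital $\Lambda$, apply that case to $B\oplus\Lambda$ and divide each factor by its central image under the augmentation. For several variables, apply the one-variable case to $\theta(zt)$, with coefficients in the algebra $(t)\Lambda[t]$, and put $z=1$. ∎

**Lemma 2.2.** *Let $B$ be a regular ring containing a field, $Q$ a finitely generated projective $B$-module, and $u:Q[t]\to B[t]$ a surjection, where $t=(t_1,\dots,t_q)$. Then $u=u(0)g$ for some $g\in\operatorname{Aut}(Q[t])$ with $g(0)=1$.*

*Proof.* By the theorem of Lindel and Popescu [Li, Po], finitely generated projective $B[t]$-modules are extended from $B$. Thus $\ker u\cong(\ker u(0))[t]$. Choosing splittings gives an automorphism $g'$ with $u=u(0)g'$. Take $g=g'(0)^{-1}g'$. ∎

**Lemma 2.3.** *Let a simplicial group $K$ act on a simplicial set $M$. Suppose that every simplex lies in the orbit of a constant simplex. Then $M$ is a Kan complex, and the orbit map $K\to M$ of every vertex is a Kan fibration.*

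*Proof.* The orbits of vertices are simplicial subsets that cover $M$, and any two are equal or disjoint. Each is a quotient of $K$ by a simplicial subgroup. The quotient map is a principal fibration, hence a surjective Kan fibration [May, §18]. ∎

**Lemma 2.4.** *Let $X$ be a finite-dimensional Noetherian scheme and $\mathcal E$ a sheaf of spaces on $X$ with simple stalks. If $H^{i+1}(X,\pi_i\mathcal E)=0$ for all $i\ge1$, then $\mathcal E(X)\ne\emptyset$.*

*Proof.* The Postnikov tower of $\mathcal E$ converges [Lu, 7.2.1.10, 7.2.4.17], and $\tau_{\le0}\mathcal E$ is the final sheaf. The fibre of $\tau_{\le i}\mathcal E$ over a global section of $\tau_{\le i-1}\mathcal E$ is an $i$-gerbe banded by $\pi_i\mathcal E$. It has a section because its class in $H^{i+1}(X,\pi_i\mathcal E)$ vanishes [Lu, §7.2.2]. So we can lift successively through the tower. ∎

## 3. A sheaf of spaces of generators

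In this section $R$ is any Noetherian ring, $I$ and $\mathfrak a$ are ideals, $E$ is a finitely generated projective module, and $f:E\to I$ is a linear map. For a flat $R$-algebra $C$, put
$$Y(C)=\{F:E_C\to IC\text{ surjective}\ :\ (F-f)(E_C)\subset\mathfrak aIC\},$$
$$G(C)=\{g\in\operatorname{Aut}(E_C)\ :\ (g-1)E_C\subset\mathfrak aE_C\}.$$
Both are Zariski sheaves and commute with filtered colimits in $C$. The group $G$ acts on $Y$ on the right, by composition. Define a simplicial subset $D(C)\subset\operatorname{Sing}Y(C)$ by
$$D(C)_q=\{Fg\ :\ F\in Y(C),\ g\in G(C[\Delta^q])\}.$$
Its vertex set is $Y(C)$. By Lemma 2.3 it is a Kan complex, and each orbit map $\operatorname{Sing}G(C)\to D(C)$ is a Kan fibration. Because we keep only the homotopies induced by $G$, the next theorem needs no regularity.

**Theorem 3.1.** *There is a sheaf of spaces $\mathcal D$ on $X=\operatorname{Spec}R$ whose restriction to principal open sets is $U\mapsto D(\mathcal O(U))$. Its stalk at $x$ is $D(\mathcal O_{X,x})$. In particular, if $\mathcal D$ has a global section, then $Y(R)\neq\emptyset$.*

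*Proof.* Let $B$ be a localisation of $R$ and let $a,b\in B$ be comaximal. Put $B_1=B_a$, $B_2=B_b$ and $B_{12}=B_{ab}$. Say that a functor $\Psi$ to spaces *satisfies excision* if
$$\Psi(B)\longrightarrow L\Psi:=\Psi(B_1)\times^h_{\Psi(B_{12})}\Psi(B_2)$$
is an equivalence. Steps 1–3 prove this for $D$. Write $\rho:D(B)\to LD$ for the map in question.

**Step 1: $\rho$ is surjective on $\pi_0$.** A vertex of $LD$ consists of $F_1\in Y(B_1)$, $F_2\in Y(B_2)$ and an edge between them in $D(B_{12})$. The edge has the form $F_1g(t)$, where $g\in G(B_{12}[t])$, $g(0)=1$ and $F_1g(1)=F_2$.

Lemma 2.1, applied to $\Lambda=\operatorname{Hom}(E_B,\mathfrak aE_B)$, gives $g=g_1g_2^{-1}$ with $g_i\in G(B_i[t])$ and $g_i(0)=1$. The maps $F_1g_1(1)$ and $F_2g_2(1)$ agree over $B_{12}$, so they glue to some $F\in Y(B)$. Put
$$\Gamma(s,t)=F_1\,g(s+t-st)\,g_2(s).$$
This defines a map $\Delta^1\times\Delta^1\to D(B_{12})$ with
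$$\Gamma(0,t)=F_1g(t),\quad\Gamma(1,t)=F,\quad\Gamma(s,0)=F_1g_1(s),\quad\Gamma(s,1)=F_2g_2(s).$$
Hence $(F_1g_1,\Gamma,F_2g_2)$ is an edge of $LD$ from the given vertex to $\rho(F)$.

**Step 2: transporters satisfy excision.** Fix $F,F'\in Y(B)$. For flat $B$-algebras $C$, put
$$\operatorname{Tr}(C)=\{g\in G(C):Fg=F'\},\qquad H(C)=\{g\in G(C):Fg=F\}.$$
We show that $\operatorname{Sing}\operatorname{Tr}$ satisfies excision. If $\operatorname{Tr}(B_1)$ or $\operatorname{Tr}(B_2)$ is empty, both sides are empty. So choose $\gamma_i\in\operatorname{Tr}(B_i)$.

Let $\Lambda_F=\{\lambda\in\Lambda:F\lambda=0\}$, a right ideal of $\operatorname{End}(E_B)$. By flatness, $H(C)=(1+\Lambda_F\otimes_BC)^\times$. The simplicial group
$$K=\operatorname{Sing}H(B_1)\times\operatorname{Sing}H(B_2)$$
acts on $\operatorname{Sing}H(B_{12})$ by $(h_1,h_2)\cdot h=h_1hh_2^{-1}$.

Every simplex $h(t)$ lies in the orbit of the constant simplex $c=h(0)$. To see this, glue $(\Lambda_F)_a$ and $(\Lambda_F)_b$ along conjugation by $c$, and apply Lemma 2.1 to the resulting $B$-algebra and to $h(t)c^{-1}$. This gives $h(t)c^{-1}=h_1\cdot ch_2^{-1}c^{-1}$ with $h_i\in H(B_i[t])$, as required.

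Now consider
$$\delta:\operatorname{Sing}\operatorname{Tr}(B_1)\times\operatorname{Sing}\operatorname{Tr}(B_2)\to\operatorname{Sing}H(B_{12}),\qquad(g_1,g_2)\mapsto g_1g_2^{-1}.$$
Writing $g_i=h_i\gamma_i$ identifies $\delta$ with the orbit map of $\gamma_1\gamma_2^{-1}$. By Lemma 2.3, $\delta$ is a Kan fibration. Its fibre over $1$ is $\operatorname{Sing}\operatorname{Tr}(B)$.

Its homotopy fibre over $1$ is $L\operatorname{Sing}\operatorname{Tr}$, because the isomorphism
$$\operatorname{Tr}\times\operatorname{Tr}\cong H\times\operatorname{Tr},\qquad(g_1,g_2)\mapsto(g_1g_2^{-1},g_2),$$
carries the diagonal to $\{1\}\times\operatorname{Tr}$. This proves excision for $\operatorname{Sing}\operatorname{Tr}$. The same argument, with $\Lambda$ in place of $\Lambda_F$, proves it for $\operatorname{Sing}G$.

**Step 3: $\rho$ is an equivalence.** Fix $F\in Y(B)$. Its orbit maps give a commutative square
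$$\begin{array}{ccc}\operatorname{Sing}G(B)&\longrightarrow&D(B)\\ \downarrow&&\downarrow\rho\\ L\operatorname{Sing}G&\longrightarrow&LD.\end{array}$$
The horizontal homotopy fibres over a vertex $F'$ and over $\rho(F')$ are $\operatorname{Sing}\operatorname{Tr}(B)$ and $L\operatorname{Sing}\operatorname{Tr}$. By Step 2, the square is homotopy cartesian and its left arrow is an equivalence. Hence the homotopy fibre of $\rho$ over $\rho(F)$ is contractible. Since $F$ was arbitrary, Step 1 shows that $\rho$ is an equivalence.

**Step 4: descent.** Let $U=\operatorname{Spec}B$ be a principal open set, covered by finitely many principal open sets $U_{a_i}$. For principal $W\subset U$, let $\check D(W)$ be the homotopy limit of $D$ over the Čech nerve of the cover $(W_{a_i})$. Homotopy limits commute, so $\check D$ also satisfies excision.

Let $\Sigma$ be the set of $a\in B$ such that $D(\mathcal O(W))\to\check D(W)$ is an equivalence for all principal $W\subset U_a$. It is closed under multiplication by $B$. It is closed under addition by excision, since any $W\subset U_{a+b}$ equals $W_a\cup W_b$. It contains each $a_i$, since for $W\subset U_{a_i}$ the cover contains $W$ itself. Thus $1\in\Sigma$.

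So $D$ satisfies descent on the principal open sets. These form a basis of quasi-compact opens that is closed under finite intersections, so $D$ extends to a sheaf $\mathcal D$. The description of the stalks follows because $D$ commutes with filtered colimits. ∎

## 4. Homotopy sheaves of unimodular rows

In this section $A$ is a regular ring containing a field and $P$ has rank $n\ge2$. Put $S=\operatorname{Spec}A$ and $X=\operatorname{Spec}A[T]$. Let $p:X\to S$ be the projection and $\iota:S\to X$ the zero section.

For an $A$-algebra $C$, let $\operatorname{Um}(C)$ be the set of surjections $P\otimes_AC\to C$. Put $\mathcal U=\operatorname{Sing}\operatorname{Um}$. Where $P$ is free, $\mathcal U=\operatorname{Sing}(\mathbb A^n\smallsetminus0)$.

Let $k\subset A$ be the prime field, which is perfect. Let $\mathcal L$ be the motivic localisation of $\mathbb A^n_k\smallsetminus0$, and let $\pi_i^{\mathbb A^1}$ be its Nisnevich homotopy sheaves. We use the following results.

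* **(a)** For every smooth affine $k$-scheme $U$, the map $\operatorname{Sing}(\mathbb A^n\smallsetminus0)(U)\to\mathcal L(U)$ is an equivalence [AHW, II, §4.2].
* **(b)** The sheaf $\pi_i^{\mathbb A^1}$ is trivial for $i\le n-2$. For $i\ge1$ it is abelian and strictly $\mathbb A^1$-invariant, meaning that its Nisnevich cohomology on smooth $k$-schemes is $\mathbb A^1$-invariant. Its Zariski and Nisnevich cohomology agree on such schemes. See [Mo, 5.43, 5.46, 6.1, 6.2, 6.38]; for $n=2$ one has $\pi_1^{\mathbb A^1}=\mathbf K_2^{MW}$ [Mo, §7.3]. Over finite fields these results use the presentation lemma of [HK]. See also [Ba].
* **(c)** Every regular $k$-algebra is a filtered colimit of smooth $k$-algebras [Po].

**Proposition 4.1.** *The presheaves $\mathcal U$ on $X$ and on $S$ have simple, $(n-2)$-connected stalks. Let $M_i^X$ and $M_i^S$ be their homotopy sheaves, and put*
$$N_i=\ker(M_i^X\to\iota_*M_i^S).$$
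*Then $N_i=0$ for $i\le n-2$, and $H^q(X,N_i)=0$ for all $i\ge1$ and $q\ge0$.*

*Proof.* Suppose first that $P$ is free, so that $\mathcal U$ is defined on all $k$-algebras and pointed by the row $e_1$.

Let $O$ be a local ring of a smooth $k$-scheme. By (b), the higher Nisnevich cohomology of $\pi_i^{\mathbb A^1}$ on $\operatorname{Spec}O$ vanishes. By (a) and the Nisnevich Postnikov tower, $\mathcal U(O)$ is connected and $\pi_i\mathcal U(O)=\pi_i^{\mathbb A^1}(O)$. So on a smooth $k$-scheme the Zariski homotopy sheaves of $\mathcal U$ are the restrictions of the $\pi_i^{\mathbb A^1}$.

By (c), write $A=\varinjlim A_\alpha$ with $A_\alpha$ smooth over $k$. The functor $\mathcal U$ commutes with filtered colimits, so its stalks on $X$ and $S$ are $(n-2)$-connected. For $n\ge3$ they are therefore simple. For $n=2$, the first-row map $\operatorname{Sing}SL_2(O)\to\mathcal U(O)$ is a principal fibration with contractible fibre $\operatorname{Sing}\mathbb G_a(O)$. The stalks are then equivalent to connected simplicial groups, so they are again simple.

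Comparing stalks shows that $M_i^X$ is the colimit of the inverse images of $\pi_i^{\mathbb A^1}|_{\operatorname{Spec}A_\alpha[T]}$, and similarly for $M_i^S$. Zariski cohomology commutes with such limits of affine schemes. Hence (b) shows that
$$p^*:H^q(S,M_i^S)\to H^q(X,M_i^X) \tag{2}$$
is an isomorphism for all $q$.

For general $P$, apply this to the affine open subsets of $S$ on which $P$ is free. This gives the assertions about stalks, and shows that the natural map $M_i^S\to Rp_*M_i^X$ is an isomorphism. So (2) is an isomorphism for every $P$.

Since $p\iota=\mathrm{id}$, the map $M_i^X\to\iota_*M_i^S$ is surjective on stalks. On cohomology it induces a left inverse of (2), hence an isomorphism. The long exact sequence gives $H^q(X,N_i)=0$. ∎

## 5. Proof of Theorem A

Put $E=P[T]$ and $\mathfrak a=I\mathfrak t$, and lift the given surjection to a linear map $f:E\to I$. We use the notation of §3, and must show that $Y(R)\ne\emptyset$. If $I=R$, the constant map $f(0)$ lies in $Y(R)$. So assume $I\neq R$, which forces $n\ge2$.

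Put $Z=V(I)$, and let $j:\Omega=X\smallsetminus Z\to X$ be the inclusion. Let $V\subset X$ be the open set on which $f$ maps onto $I$. Since $I=f(E)+\mathfrak aI$, Nakayama's lemma shows that $V\supset Z\cup V(\mathfrak t)$.

### 5.1. The case where $A$ is regular, finite-dimensional and contains a field

**Claim.** *The sheaf $\mathcal D|_\Omega$ has simple stalks, and the inclusion into $\mathcal U$ identifies $\pi_i(\mathcal D|_\Omega)$ with $N_i|_\Omega$.*

Let $x\in\Omega$ and $O=\mathcal O_{X,x}$. Then $IO=O$ and $\mathfrak aO=\mathfrak tO$. Because $O$ is local, Lemma 2.2 shows that $GL_n(O[\Delta^q])$ acts transitively on $\mathcal U(O)_q$. If $x\notin V(\mathfrak t)$, it follows that $D(O)=\mathcal U(O)$, which is the claim at $x$.

Suppose that $x\in V(\mathfrak t)$. Then $\bar O=O/\mathfrak tO$ is a local ring of $A$, and $O\to\bar O$ has a ring section. So the reduction map
$$\sigma:\mathcal U(O)\to\mathcal U(\bar O)$$
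has a section.

The map $\sigma$ is also a Kan fibration. Indeed, by Lemma 2.3 the orbit maps from $\operatorname{Sing}GL_n(O)$ to both spaces are surjective Kan fibrations. A horn in $\mathcal U(O)$ can therefore be lifted to the group and filled there, over any prescribed simplex of $\mathcal U(\bar O)$.

The fibre of $\sigma$ over $\bar f$ is $\operatorname{Sing}Y(O)$, and we check that it equals $D(O)$. Since $x\in V$, we may choose a basis of $E_O$ in which $f=e_1$. Let $u=e_1g$ be a simplex of the fibre, with $g\in GL_n(O[\Delta^q])$. View the reduction $\bar g$ as a matrix over $O[\Delta^q]$ by means of the ring section. Then $e_1\bar g=e_1$, so $u=f\cdot\bar g^{-1}g$ with $\bar g^{-1}g\in G(O[\Delta^q])$.

The long exact sequence of the split fibration $\sigma$ now shows that $D(O)$ is connected and that
$$\pi_iD(O)=\ker\big(\pi_i\mathcal U(O)\to\pi_i\mathcal U(\bar O)\big)=(N_i)_x.$$
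These groups inject into the homotopy groups of the simple space $\mathcal U(O)$, compatibly with the action of $\pi_1$. So $D(O)$ is simple, and the claim is proved.

We now replace the stalks along $Z$ by points. Identify each open subset of $X$ with the sheaf it represents, whose stalks are a point inside the subset and empty outside it. The map $f$ is a section of $\mathcal D$ over $V$. Form the homotopy pushout of sheaves
$$\begin{array}{ccc}V\cap\Omega&\xrightarrow{\ f\ }&\mathcal D\times\Omega\\ \downarrow&&\downarrow\\ V&\longrightarrow&\mathcal E.\end{array}$$
The projection $\mathcal D\times\Omega\to\mathcal D$ and the section $f:V\to\mathcal D$ induce a map $\mathcal E\to\mathcal D$.

Over $\Omega$ the left arrow is an isomorphism, so $\mathcal E|_\Omega\simeq\mathcal D|_\Omega$. At $z\in Z$, both sheaves in the top row have empty stalk and $V$ has a one-point stalk, so $\mathcal E_z$ is contractible. Hence $\mathcal E$ has simple stalks, and
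$$\pi_i\mathcal E=j_!(N_i|_\Omega).$$

There is an exact sequence
$$H^i(Z,N_i|_Z)\longrightarrow H^{i+1}\big(X,j_!(N_i|_\Omega)\big)\longrightarrow H^{i+1}(X,N_i).$$
The right-hand group is zero by Proposition 4.1. The left-hand group is zero for $i\le n-2$, because then $N_i=0$. It is zero for $i\ge n-1$ by Grothendieck's vanishing theorem, because $\dim Z\le n-2$.

By Lemma 2.4, $\mathcal E$ has a global section. Hence so does $\mathcal D$, and Theorem 3.1 gives $Y(R)\neq\emptyset$.

### 5.2. The general case

Put $J=I\cap A$ and $A'=A_{1+J}$. The maximal ideals of $A'$ correspond to those of $A$ that contain $J$. So $A'$ is a finite product of regular domains. Each factor contains a field, since its localisations at maximal ideals do.

**Each factor $B$ is finite-dimensional.** A maximal ideal $\mathfrak m$ of $B$ contains $JB=IB[T]\cap B$. It therefore contains $\mathfrak q=\mathfrak p\cap B$ for some minimal prime $\mathfrak p$ of $IB[T]$. The ideal $I$ is generated by $n$ elements at $\mathfrak p$, so $\operatorname{ht}\mathfrak q\le\operatorname{ht}\mathfrak p\le n$.

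By generic freeness, $(B/\mathfrak q)_c\to(B[T]/\mathfrak p)_c$ is faithfully flat for some nonzero $c\in B/\mathfrak q$. Thus $\dim(B/\mathfrak q)_c\le n-2$. Inverting a nonzero element of a Noetherian local domain lowers its dimension by at most one, so $\dim(B/\mathfrak q)_{\mathfrak m}\le n-1$. Since $B_{\mathfrak m}$ is regular,
$$\dim B_{\mathfrak m}=\operatorname{ht}\mathfrak q+\dim(B/\mathfrak q)_{\mathfrak m}\le2n-1.$$

**Patching.** By §5.1, $Y(A'[T])\neq\emptyset$. So there are $b\in1+J$ and $F\in Y(A_b[T])$. Let $h_1,\dots,h_m$ generate $J$, and put $W=\bigcup X_{h_l}$. Then $X=W\cup X_b$. On $W$ we have $I=(1)$, and the constant map $f(0)$ is a section of $\mathcal D$.

For $h\in J$, the simplices of $\operatorname{Sing}Y(A'_h[T])$ are the elements $u\in\operatorname{Um}(A'_h[\Delta^q][T])$ with $u|_{T=0}=f(0)$. By Lemma 2.2, applied to each factor of $A'_h[\Delta^q]$, they all lie in $D(A'_h[T])$. The homotopy $u(T)\mapsto u(sT)$ then shows that $D(A'_h[T])$ is contractible.

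The space $\mathcal D(W\cap X_b)$ is a finite homotopy limit of the spaces $D(A_{bh}[T])$, where $h$ runs over the nonempty products of distinct $h_l$. Filtered colimits commute with finite homotopy limits, so
$$\varinjlim_{b\in1+J}\mathcal D(W\cap X_b)$$
is contractible. After replacing $b$ by a multiple in $1+J$, the sections $F$ and $f(0)$ are therefore joined by a path in $\mathcal D(W\cap X_b)$. They glue to a global section of $\mathcal D$, and Theorem 3.1 gives $Y(R)\ne\emptyset$. ∎

## 6. Optimality, and Murthy's conjecture

The examples are algebraic versions of the Hopf link. Let $k$ be a field and $B=k[x_1,\dots,x_n,y]$, where $y$ is a possibly empty list of variables. Let $q\in B$ be a nonconstant polynomial such that $q\equiv1\bmod(x)$ and $C=B/(q)$ is smooth over $k$. In $B[w]=B[w_1,\dots,w_{n-1}]$, put
$$I_1=(x_1,\dots,x_n),\qquad I_2=(w_1,\dots,w_{n-1},q),\qquad I=I_1\cap I_2.$$
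The ideals $I_1$ and $I_2$ are comaximal, and each is generated by a regular sequence of length $n$. Hence $I=I_1I_2$, and $I/I^2\cong I_1/I_1^2\times I_2/I_2^2$ is free of rank $n$ over $B[w]/I$.

### Proof of Theorem B

Take $B=\mathbb R[x]$ and $q=1-\sum x_i^2$. Put $A=\mathbb R[x,w_2,\dots,w_{n-1}]$ and $T=w_1+1$. Then $A[T]=B[w]$, and $V(I)$ is smooth of dimension $n-1$. Since $I_2$ is comaximal with $I_1^2T$,
$$I/I^2T\cong I_1/I_1^2T\times I_2/I_2^2.$$
Take the surjection given by $(x_1,\dots,x_n)$ on the first factor and by $(w_1,\dots,w_{n-1},q)$ on the second.

Suppose that it lifts to a row $F$ generating $I$. For real $s>0$, define $F_s:\mathbb R^n\to\mathbb R^n$ by evaluating $F$ at $w=(s,0,\dots,0)$. This map vanishes only at the origin, where its derivative is the identity. So $F_s:S^{n-1}\to\mathbb R^n\smallsetminus0$ has degree $1$.

On the other hand, the congruence modulo $I_2^2$ gives $F_s=se_1+O(s^2)$ uniformly on $S^{n-1}$. So the degree is $0$ for small $s$, a contradiction. ∎

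### Proof of Theorem C

A unimodular row is *completable* if it is a row of an invertible matrix.

**Proposition 6.1.** *In the setting at the start of this section, if $I$ is generated by $n$ elements, then the unimodular row $x=(x_1,\dots,x_n)$ is completable over $C$.*

*Proof.* Let the row $F(x,y,w)$ of length $n$ generate $I$. Let $\Phi(x,y,s)$ be its value at $w=(s,0,\dots,0)$.

The image of $I=I_1I_2$ in $C[s]$ is $(s)$. So in $C[s]$ we have $\Phi=s\,v(s)$ for a unimodular row $v(s)$. Both $F$ and $(w_1,\dots,w_{n-1},q)$ are bases of the $C$-module $I_2/I_2^2$, and $v(0)$ consists of the coefficients of $w_1$ in the transition matrix. So $v(0)$ is completable. By Lemma 2.2, so is $v(1)$.

Next, $\Phi(x,y,1)$ generates the ideal $(x)\subset B$. Substituting $sx$ for $x$ gives
$$\Phi(sx,y,1)=s\,u(s),$$
where the row $u(s)$ generates $(x)B[s]$. Thus $u(s)$ is unimodular over $C[s]$, and $u(1)=v(1)$ over $C$. By Lemma 2.2, $u(0)$ is completable over $C$.

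Finally, $u(0)$ is the part of $\Phi(x,y,1)$ that is linear in $x$. So $u(0)=xM$ for an $n\times n$ matrix $M$ over $k[y]$. This matrix is invertible, because $\Phi(x,y,1)$ generates $(x)/(x)^2\cong k[y]^n$. Hence $x$ is completable. ∎

Now take $q=1-\sum x_iy_i$. Over any field, the row $(x_1^{m_1},\dots,x_n^{m_n})$ is completable over $C$ only if $(n-1)!$ divides $m_1\cdots m_n$. This is a theorem of Suslin [Su] and of Mohan Kumar and Nori [Sw, §17]. For $n\ge3$ the row $x$ is therefore not completable, and Proposition 6.1 gives $\mu(I)>n$.

Choose $f=(f_1,\dots,f_n)$ with $I=(f)+I^2$. The ideal $I/(f)$ is finitely generated and equal to its square, so it is generated by an idempotent. Hence there are $e\in I$ and a row $b$ with
$$I=(f,e),\qquad e(1-e)=f\cdot b.$$
Thus $\mu(I)=n+1$.

For the irreducible example, put $h=1-e$, which is nonzero. Take new variables $z=(z_1,\dots,z_n)$ and define
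$$a=f+h^2z,\qquad\mathfrak p=\big(a_1,\dots,a_n,\ 1-h+h\,(z\cdot b)\big)\subset B[w,z].$$
The element $h$ is invertible modulo $\mathfrak p$, with inverse $1-z\cdot b$. Moreover
$$h\big(1-h+h\,(z\cdot b)\big)=a\cdot b,$$
so $\mathfrak p_h=(a)_h$ is the ideal of the graph $z=-f/h^2$. It follows that $B[w,z]/\mathfrak p\cong B[w]_h$ is a smooth domain, and that $\mathfrak p/\mathfrak p^2$ is free with basis $a_1,\dots,a_n$.

Setting $z=0$ maps $\mathfrak p$ onto $I$. Hence $\mu(\mathfrak p)\ge n+1$, and $V(\mathfrak p)\subset\mathbb A_k^{4n-1}$ is not a complete intersection. ∎

**Remark 6.2.** For odd $n\ge3$ the sphere $S^{n-1}$ is not parallelisable. By Proposition 6.1, the ideal of Theorem B is then not generated by $n$ elements at all, although $\mu(I/I^2)=n=\dim V(I)+1$. So Mohan Kumar's bound is optimal over $\mathbb R$. The smallest case is
$$(x_1,x_2,x_3)\cap(1-x_1^2-x_2^2-x_3^2,\ w_1,\ w_2)\subset\mathbb R[x_1,x_2,x_3,w_1,w_2].$$
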